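\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[prop]{Definition}
\newtheorem{rk}[prop]{Remark}

\newcommand{\bS}{\mathbb S}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bH}{\mathbb H}
\newcommand{\B}{\mathrm B}
\newcommand{\Cob}{\mathrm{Cob}}
\newcommand{\haut}{\mathrm{haut}}
\newcommand{\Map}{\mathrm{Map}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\cN}{\mathcal N}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cX}{\mathcal X}
\newcommand{\Nmap}{\mathcal N^{\mathrm{map}}}
\newcommand{\Nst}{\mathcal N^{\mathrm{st}}}
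\newcommand{\Hc}{H^{\Pi}}
\newcommand{\hq}{/\!\!/}
\DeclareMathOperator*{\colim}{colim}

\title{A Madsen--Weiss theorem for Poincar\'e complexes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the Madsen--Weiss theorem for Poincar\'e complexes in every even dimension $2n\geq 4$. After stabilization by connected sum with $S^n\times S^n$, the moduli space of Poincar\'e complexes with a given boundary and an $n$-connected Spivak structure maps acyclically to the loop space of the Poincar\'e cobordism category. The result is integral, and it holds for all fundamental groups and all Spivak fibrations. By a computation of Picot, it fails in dimension $2$.
\end{abstract}

\section{Introduction}

\subsection{The two protagonists}

Cobordism categories compute the stable homology of moduli spaces of smooth even-dimensional manifolds. For surfaces this is the Madsen--Weiss theorem (\cite{MW}, \cite{GMTW}), and in higher dimensions it is due to Galatius and Randal-Williams (\cite{GRW14}, \cite{GRW17}).

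Both sides of these theorems have a homotopy-theoretic counterpart. On one side, diffeomorphisms can be replaced by self-homotopy equivalences. Write $W_{g,1}=\#^g(S^n\times S^n)\setminus \mathrm{int}(D^{2n})$. For $n\geq3$, Berglund and Madsen computed the stable rational cohomology of $\B\haut_\partial(W_{g,1})$ in \cite{BM}; see \cite{Gre} and \cite{Sto} for further rational results. On the other side, Picot built cobordism categories $\Cob_d^{\mathrm{(S)G}}(X)$ of Poincar\'e complexes over a space $X$ in \cite{Pic}. She determined the homotopy type of the oriented one for $d=2$ and found that the two sides do not agree. This led her to doubt that Poincar\'e complexes satisfy a Madsen--Weiss theorem \cite[Section 6]{Pic}. In this paper we show that they do, in every even dimension above $2$.

Let $B$ be a connected space and let $\xi\colon B\to \mathrm{BG}$ classify a stable spherical fibration. A \emph{$\xi$-structure} on a Poincar\'e pair is a lift of its Spivak fibration along $\xi$, as proposed in \cite[Subsection 2.3]{Pic}. Let $\Cob^\xi_{2n}$ be the $\infty$-category of $2n$-dimensional finite Poincar\'e cobordisms with a $\xi$-structure. For $B=X\times \mathrm{B(S)G}$ this is Picot's category. The moduli space of nullbordisms of an object $P$ is
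\[
\cN(P)=\Cob^\xi_{2n}(\emptyset,P)\simeq\coprod_{[W]}\{\xi\text{-structures on }W\text{ relative to }P\}\hq\haut_\partial(W).
\]
Let $\cN_n(P)\subset\cN(P)$ consist of the components on which the map $W\to B$ is $n$-connected. If $P$ is nonempty, boundary connected sum with $W_{1,1}$ is an endomorphism $s$ of $P$. We write $\cN_n(P)[s^{-1}]$ for the mapping telescope of its action on $\cN_n(P)$.

\subsection{Main Results}

A nullbordism of $P$ is a point of the space $\Omega_{\emptyset,P}\B\Cob^\xi_{2n}$ of paths from $\emptyset$ to $P$, and $s$ acts on this path space by an equivalence. This defines the map in our main theorem.

\begin{mainthm}\label{thmA}
Let $n\geq2$ and assume that $B$ has a finite $n$-skeleton. For every nonempty object $P$ of $\Cob^\xi_{2n}$, the map
\[
\cN_n(P)[s^{-1}]\longrightarrow \Omega_{\emptyset,P}\B\Cob^\xi_{2n}
\]
is acyclic. In particular, it induces an isomorphism on integral homology.
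\end{mainthm}

The assumption on $B$ is necessary for $\cN_n(P)$ to be nonempty. There is no other restriction on the fundamental group, $\xi$ need not come from a vector bundle, and $P$ need not be a manifold. The bound $n\geq2$ is sharp by Picot's computation; see Remark \ref{rk:sharp}.

Theorem \ref{thmA} can be read in two directions. First, it identifies the stable integral homology of self-homotopy equivalences. Let $\Omega_0$ denote the basepoint component of the loop space and $(-)^+$ the plus construction.

\begin{cor}\label{cor:haut}
Let $n\geq2$ and let $(W,P)$ be an $(n-1)$-connected finite Poincar\'e pair of dimension $2n$, with $W$ connected. Let $W\to B\xrightarrow{\xi}\mathrm{BG}$ be the Moore--Postnikov factorization of the Spivak fibration into an $n$-connected map and a map with $(n-1)$-truncated fibers. Then
\[
\Big(\colim_g\B\haut_\partial(W\natural W_{g,1})\Big)^+\simeq\Omega_0\B\Cob^\xi_{2n}.
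\]
\end{cor}

For $W=D^{2n}$, the space $B$ is the $n$-connected cover of $\mathrm{BG}$. The corollary then identifies integrally the space whose rational cohomology is expressed in \cite{BM} by Borel classes and the homology of the groups $\mathrm{Out}(F_k)$. That this space has some infinite loop structure can also be deduced from \cite{BBPTY}.

Second, Theorem \ref{thmA} describes the homotopy type of Picot's categories in all even dimensions above $2$.

\begin{cor}\label{cor:picot}
Let $n\geq2$ and let $X$ be a connected space with a finite $n$-skeleton. There are an oriented Poincar\'e pair $(W,S^{2n-1})$, with Spivak fibration $\nu_W$, and a map $f\colon W\to X$ such that $(f,\nu_W)\colon W\to X\times\mathrm{BSG}$ is $n$-connected. For any such choice, $\Omega_0\B\Cob^{\mathrm{SG}}_{2n}(X)$ is the plus construction of the component of $f$ in
\[
\colim_g\ \Map_\partial(W\natural W_{g,1},X)\hq\haut_\partial(W\natural W_{g,1}).
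\]
For example, $\Omega_0\B\Cob_4^{\mathrm{SG}}\simeq\big(\colim_g\B\haut_\partial(\mathbb{CP}^2\#W_{g,1})\big)^+$.
\end{cor}

Thus $\Omega_0\B\Cob_4^{\mathrm{SG}}$, which is defined using all Poincar\'e complexes of dimensions $3$ and $4$, only depends on the self-equivalences of one sequence of simply connected manifolds. All these statements concern the colimit over $g$. We do not prove a stable range.

We deduce Theorem \ref{thmA} from two results which hold for every connected $B$. Let $\cH\subset\Cob^\xi_{2n}$ be the subcategory with all objects, and with those morphisms $M\colon P\to P'$ for which the pair $(M,P)$ is $(n-1)$-connected.

\begin{mainthm}\label{thmB}
For $n\geq2$, the map $\B\cH\to\B\Cob^\xi_{2n}$ is an equivalence.
\end{mainthm}

\begin{mainthm}\label{thmC}
Let $n\geq2$, let $K$ be a nonempty object and let $s$ act at $K$. Every morphism $P\to P'$ of $\cH$ induces a homology equivalence
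\[
\cN_n(K\sqcup P)[s^{-1}]\longrightarrow\cN_n(K\sqcup P')[s^{-1}].
\]
\end{mainthm}

This plan is the one of Galatius and Randal-Williams. Theorems \ref{thmB} and \ref{thmC} are the analogues of \cite[Theorem 3.1]{GRW14} and \cite[Theorem 1.2]{GRW17}. Hebestreit and Steimle proved a counterpart of Theorem \ref{thmA} for chain complexes in \cite{HS}. The smooth proofs rest on transversality and handle decompositions, which are not available for families of Poincar\'e complexes. Surgery on a single Poincar\'e complex has a long history, for which we refer to \cite{Kle26}.

We replace these tools by two new arguments. The first is a general position theorem, Proposition \ref{prop:gp}. It is close to the multiple disjunction theorem of Goodwillie and Klein \cite{GK}, and it uses Klein's truncation method \cite{Kle99}. In the case needed for Theorem \ref{thmC} it is one degree better than their estimate, and it allows codimension $2$. The second argument treats handles of the middle dimension without constructing a complex of embedded $n$-discs. It shows that attaching such a handle and its dual differs from $s$ by a locally nilpotent operator on stable homology.

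\subsection{Outline of the paper}

Section \ref{s2} sets up the cobordism category, explains how to cut and paste along manifold pieces, and recalls the Blakers--Massey theorems. Section \ref{s3} proves the general position theorem. We prove Theorem \ref{thmB} in Section \ref{s4} and Theorem \ref{thmC} in Section \ref{s5}. Finally, in Section \ref{s6} we deduce Theorem \ref{thmA} and its corollaries by group completion.

\section{The Poincar\'e Cobordism Category with a Spivak structure}\label{s2}

Throughout the paper $n\geq2$, the space $B$ is connected and $\xi$ has rank $0$. Categories, limits and colimits are meant in the $\infty$-categorical sense, and finite means homotopy finite. A map is $k$-connected if its fibers are $(k-1)$-connected.

\subsection{A model by cospans}\label{s21}

Let $W$ be a space over $B$. For a map $X\to W$, let $\Sigma_WX$ be the parametrized spectrum over $W$ obtained by applying $\Sigma^\infty_+$ to the fibers. Let $\Sigma_W(X,X')$ be the cofiber of $\Sigma_WX'\to\Sigma_WX$. For a parametrized spectrum $E$ over $W$, put
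\[
T(E)=\colim_W(E\otimes\xi),\qquad \Gamma(X,X';E)=\mathrm{map}(\Sigma_W(X,X'),E).
\]
We write $T(X)$ and $T(X,X')$ for the Thom spectra $T(\Sigma_WX)$ and $T(\Sigma_W(X,X'))$.

Let $\cX_m$ be the category of spaces $X$ over $B$ equipped with a map $[X]\colon\bS^m\to T(X)$. It has pushouts, computed in spaces. A cospan $P\to W\leftarrow P'$ in $\cX_{m-1}$ amounts to a cospan of spaces over $B$ and a homotopy between the images of $[P]$ and $[P']$ in $T(W)$. It therefore gives a class $[W]\colon\bS^m\to T(W,P\sqcup P')$.

\begin{definition}
The category $\Cob^\xi_m$ is the following subcategory of the category of cospans in $\cX_{m-1}$ (see \cite{Hau}). All spaces are finite. Under the Thom isomorphism, $[P]$ makes an object $P$ into a Poincar\'e complex, and $[W]$ makes a morphism into a Poincar\'e pair $(W,P\sqcup P')$, in the sense of \cite{Wal67}. We put $\cN(P)=\Cob_m^\xi(\emptyset,P)$ and abbreviate $\Cob=\Cob^\xi_{2n}$.
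\end{definition}

We use the following standard facts; see \cite{Wal67}, \cite{Kle07} and \cite{BHKK}.
\begin{enumerate}
\item[(D1)] For $W\in\cN(P)$ of dimension $m$ and any $E$, the map $\Gamma(W,P;E)\to\Sigma^{-m}T(E)$ given by $f\mapsto T(f)[W]$ is an equivalence.
\item[(D2)] For a Poincar\'e pair $(W,P)$ over $B$, the space of fundamental classes $\bS^m\to T(W,P)$ is the space of equivalences between the Spivak fibration and $\xi|_W$.
\item[(D3)] Let $M\colon P'\to P$ be a morphism and let $\emptyset\to W'\leftarrow P'$ be a cospan of finite spaces in $\cX_{m-1}$. If $W=W'\cup_{P'}M$ lies in $\cN(P)$ and $W'\to W$ is $2$-connected, then $W'\in\cN(P')$.
\end{enumerate}
Fact (D3) is the five lemma, since every local system on $W'$ extends to $W$. By (D2), our mapping spaces are those of the introduction. For $B=X\times\mathrm{B(S)G}$, the spaces of objects and morphisms are those computed in \cite[Subsection 2.3]{Pic}, so passing from a thickening to its underlying cospan identifies Picot's model with ours.

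Disjoint union makes $\Cob$ symmetric monoidal. Let $-P$ be $P$ with the class $-[P]$. Then $\Cob(P,P')\simeq\cN(-P\sqcup P')$. In particular $-P\sqcup P$ bounds, so $\B\Cob$ is an infinite loop space. Reading a cospan $M\colon P\to P'$ backwards gives a morphism $\overline M\colon P'\to P$, and this defines an equivalence $\Cob^{\mathrm{op}}\simeq\Cob$. We often write composition by juxtaposition. Composition with a morphism of $\cH$ preserves the subspaces $\cN_n$.

\subsection{Charts and moves}\label{s22}

Fix a point $b_0\in B$ and a trivialization of $\xi$ at $b_0$. By a \emph{framed manifold} we mean a compact smooth stably framed manifold, possibly with corners. The constant map to $b_0$ and the Pontryagin--Thom class give it a $\xi$-structure, compatibly with gluing.

A \emph{chart} in an object $P$ of $\Cob^\xi_m$ is a decomposition $P\simeq P^\circ\cup_{\partial U}U$, where $U$ is a framed $(m-1)$-manifold and $P^\circ\in\cN(\partial U)$. The manifold $U$ may be empty. Several charts are \emph{disjoint} if they are given as disjoint codimension zero submanifolds of one chart.

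A \emph{move} $C\colon U'\to U$ is a framed cobordism relative to $\partial U'=\partial U$. It defines a morphism $P^\circ\cup U'\to P^\circ\cup U$. This is a pushout in $\cX_{m-2}$ with a fixed diagram of manifolds. Hence moves in disjoint charts commute coherently, and $r$ such moves define an $r$-cube in $\Cob^\xi_m$.

A move has \emph{index $\geq c$} if it is built from $U'$ by handles of index at least $c$. Then $(C,U')$ is $(c-1)$-connected and $(C,U)$ has relative dimension at most $m-c$. An \emph{elementary move of index $c$} is a framed handle
\[
D^k\times D^c\colon\ D^k\times S^{c-1}\longrightarrow S^{k-1}\times D^c,\qquad k+c=m.
\]
Suppose that its target is a chart of $P$, and choose disjoint discs $D_1,D_2,\ldots$ in the interior of $D^c$. We call the moves $C_i=D^k\times D_i$ \emph{parallel copies} of the handle. For a finite set $\tau$ of indices, let $P_\tau$ be the result of surgery on the $S^{k-1}\times D_i$ with $i\in\tau$. Thus $C_i$ is a morphism $P_{\tau\cup i}\to P_\tau$ for $i\notin\tau$.

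\begin{lem}\label{lem:parallel}
If $c\geq2$ and $\tau\neq\emptyset$, then $C_i\colon P_{\tau\cup i}\to P_\tau$ has a right inverse which is an elementary move of index $c-1$.
\end{lem}

\begin{proof}
Pick $j\in\tau$ and a disc $D'\subset D^c$ whose interior contains $D_i\cup D_j$ and which misses the other discs indexed by $\tau$. The move $D^k\times(D'\setminus\mathrm{int}(D_i\cup D_j))$ is built from $D^k\times\partial D'$ by one handle of index $c-1$. Its composite with $C_i$ is the product cobordism $D^k\times(D'\setminus\mathrm{int}(D_j))$, which is an equivalence.
\end{proof}

A \emph{base chart} is a chart $D^{2n-1}$. Attaching a trivial $n$-handle in it, with the standard framing of $S^n\times D^n$, is an elementary move $t$. We define the stabilization by $s=\overline t\,t$. Thus $sW=W\natural W_{1,1}$.

\subsection{Recollections on cubes}\label{s23}

For a finite set $\sigma$, a \emph{$\sigma$-cube} is a contravariant functor $\tau\mapsto X_\tau$ on the subsets of $\sigma$. Its \emph{matching map} at $\tau$ is $X_\tau\to\lim_{\tau'\subsetneq\tau}X_{\tau'}$. The cube is $k$-cartesian if the matching map at $\sigma$ is $k$-connected, and $k$-cocartesian is the dual notion. If the matching maps at all nonempty $\tau$ are $k$-connected, then all faces of positive dimension are $k$-cartesian.

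A map of $\sigma$-cubes is itself a cube. It is $0$-cartesian if and only if, for each point in the initial vertex of the target, the matching map at $\sigma$ of the cube of fibers is surjective on $\pi_0$. Such maps are closed under composition \cite[Section 1]{Goo}.

We use the Blakers--Massey theorems in the form of \cite[Theorems 2.5 and 2.6]{Goo}. Let $k(\tau)\geq0$ be a monotone function of the nonempty subsets $\tau\subset\sigma$, and let $\mu$ be the minimum of $\sum_\alpha k(\tau_\alpha)$ over all partitions $\{\tau_\alpha\}$ of $\sigma$.
\begin{enumerate}
\item[(BM1)] If every face in the directions $\tau$ is $k(\tau)$-cocartesian, the cube is $(\mu+1-|\sigma|)$-cartesian.
\item[(BM2)] If every face in the directions $\tau$ is $k(\tau)$-cartesian, the cube is $(\mu-1+|\sigma|)$-cocartesian.
\end{enumerate}

\begin{lem}\label{lem:descent}
Let $X$ be a contravariant functor from the finite subsets of $\{1,2,\ldots\}$ to spaces. If the matching maps at all nonempty $\tau$ are surjective on $\pi_0$, then $\colim_{\tau\neq\emptyset}X_\tau\to X_\emptyset$ is an equivalence.
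\end{lem}

\begin{proof}
By (BM2), the restriction of $X$ to the subsets of $\{1,\ldots,N\}$ is $(N-1)$-cocartesian. Now let $N$ go to infinity.
\end{proof}

For an unbased space $F$, let $QF$ be the fiber of $\Omega^\infty\Sigma^\infty_+F\to\Omega^\infty\bS$ over $1$.

\begin{lem}\label{lem:freud}
Let $F_\bullet$ be a cube of $(n-1)$-connected spaces whose faces of dimension $r$ are $(n+r-1)$-cocartesian for all $r\geq1$. Then $F_\bullet\to QF_\bullet$ is $(2n-1)$-cartesian. The assumption on the faces holds if all matching maps are $n$-connected.
\end{lem}

\begin{proof}
The last sentence is (BM2). For the first, choose a basepoint in the initial vertex. The pushout squares defining the $\Sigma F_\tau$ form a cube with two more directions. Its faces containing both new directions are cocartesian, and all its other faces of dimension $r$ are $(n+r-1)$-cocartesian. A partition into $q\geq2$ blocks therefore contributes at least $1+q(n-1)\geq 2n-1$ in (BM1). So $F_\bullet\to\Omega\Sigma F_\bullet$ is $(2n-1)$-cartesian. The cube $\Sigma F_\bullet$ satisfies the assumption with $n+1$ in place of $n$, so we may iterate and pass to the colimit.
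\end{proof}

\section{General position for Poincar\'e complexes}\label{s3}

In this section we show that handles of codimension greater than $n$ can be embedded in a Poincar\'e complex, and can be moved off handles of codimension at least $n$.

Let $m\leq2n$, let $P$ be an object of $\Cob^\xi_m$, and let $\sigma$ be a finite set with $0\notin\sigma$. Suppose given disjoint charts $U_i$ in $P$ and moves $C_i\colon U_i'\to U_i$ for $i\in\{0\}\cup\sigma$. We assume that
\[
C_0\text{ has index }\geq n+1,\qquad C_i\text{ has index }\geq n\text{ for }i\in\sigma.
\]
For $\tau\subset\sigma$, let $P_\tau$ be obtained from $P$ by replacing $U_i$ with $U_i'$ for $i\in\tau$. Let $P'_\tau$ be obtained by also replacing $U_0$ with $U_0'$. The move $C_0$ defines a map of cubes $M_\tau\colon P'_\tau\to P_\tau$. We drop the index $\tau$ when it is fixed.

\begin{prop}\label{prop:gp}
\begin{enumerate}
\item[(a)] Let $\sigma=\emptyset$ and $W\in\cN(P)$. Let $f\colon C_0\to W$ be a map over $B$ extending the given map on $U_0$. Then there are $W'\in\cN(P')$ and an equivalence $MW'\simeq W$ whose restriction to $C_0$ is homotopic to $f$, over $B$ and relative to $U_0$.
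\item[(b)] If $\sigma\neq\emptyset$, the map of cubes $\cN(P'_\bullet)\to\cN(P_\bullet)$ is $0$-cartesian.
\end{enumerate}
\end{prop}

In the situation of (a) we say that $f$ is \emph{embedded}, with complement $W'$. We first construct the fiberwise suspension spectrum of the complement, and then the complement itself.

\subsection{Stable complements}

Let $\Nmap_\tau$ be the space of pairs $(W,f)$ with $W\in\cN(P_\tau)$ and $f$ as in (a). Such a pair gives a map $M\to W$. Put
\[
E=\Sigma_W(M,P')=\Sigma_W(C_0,U_0').
\]
The homotopy from $[P']$ to $[P]$ in $T(M)$, followed by the nullhomotopy of $[P]$ in $T(W)$, defines a class $z\colon\bS^m\to T(W,P')$. The classes $z$ and $[W]$ have the same image in $T(W,M)$.

A \emph{stable complement} of $f$ is a retraction $\phi\colon\Sigma_W(W,P')\to E$ of the canonical map, together with a nullhomotopy of $T(\phi)z$. Let $\Nst_\tau$ be the space of pairs $(W,f)$ with a stable complement. If $W=MW'$, then $\Sigma_W(W,P')=\Sigma_W(W',P')\oplus E$ and $z=([W'],0)$. This gives a factorization
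\begin{equation}\label{eq:factor}
\cN(P'_\bullet)\longrightarrow\Nst_\bullet\longrightarrow\Nmap_\bullet\longrightarrow\cN(P_\bullet).
\end{equation}
These are maps of cubes. Indeed, along $j\colon W\to W\cup C_i$ we compose $f$ with $j$, and we extend $\phi$ by zero: we collapse $C_i$ and then apply $j_!\phi$.

A point of $\cN(P_\sigma)$ determines a strongly cocartesian cube of spaces $W_\bullet$ with $(n-1)$-connected edges. By (BM1),
\begin{equation}\label{eq:W}
\text{every face of $W_\bullet$ of dimension $r\geq1$ is $(1+r(n-2))$-cartesian.}
\end{equation}

\begin{lem}\label{lem:map}
If $\sigma\neq\emptyset$, the map $\Nmap_\bullet\to\cN(P_\bullet)$ is $0$-cartesian.
\end{lem}

\begin{proof}
We must lift a map from $C_0$, relative to $U_0$, along the matching map of $W_\bullet$ at $\sigma$. This map is $(n-1)$-connected by \eqref{eq:W}, and $(C_0,U_0)$ has dimension at most $n-1$.
\end{proof}

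Now fix a point of $\Nmap_\sigma$. For $w\in W_\tau$, the fibers $E_{\tau'}(w)$ over the images of $w$ form a $\tau$-cube of spectra.

\begin{lem}\label{lem:E}
The total fiber of every face of $E_\bullet(w)$, including every vertex, is $(n+1)$-connective.
\end{lem}

\begin{proof}
The cells of $(C_0,U_0')$ give a finite filtration of $E_\bullet(w)$. Its quotients have the form $\Sigma^j\Sigma^\infty_+\Omega_{x,w}W_\bullet$, with $j\geq n+1$ and $x\in C_0$. By \eqref{eq:W}, the faces of positive dimension of the cube of path spaces $\Omega_{x,w}W_\bullet$ are $0$-cartesian. By (BM2), those of dimension $r$ are $(r-1)$-cocartesian. After applying $\Sigma^\infty_+$, their total cofibers are $r$-connective, so their total fibers are connective.
\end{proof}

\begin{lem}\label{lem:stable}
For every $\sigma$, the map $\Nst_\bullet\to\Nmap_\bullet$ is $0$-cartesian.
\end{lem}

\begin{proof}
Restriction and evaluation on $z$ define a map of spectra, natural in $\tau$,
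\[
\Gamma(W,P';E)\longrightarrow\Gamma(M,P';E)\oplus\Sigma^{-m}T(E).
\]
The space of stable complements is the fiber over $(\id,0)$ of the induced map of infinite loop spaces. The obstruction to extending a compatible family of stable complements to the vertex $\sigma$ thus lies in $\pi_{-1}$ of the total fiber of the cube of fiber spectra.

The fiber spectrum is the fiber of the composite $\Gamma(W,M;E)\to\Gamma(W,P;E)\to\Sigma^{-m}T(E)$. The second map is an equivalence by (D1). So the fiber spectrum is $\Sigma^{-1}\Gamma(C_0,U_0;E_\tau)$, naturally in $\tau$. By Lemma \ref{lem:E}, the total fiber of this cube has no homotopy below degree $(n+1)-(n-1)-1=1$. The obstruction therefore vanishes.
\end{proof}

\subsection{From stable complements to complements}

We need the following form of Klein's truncation lemma \cite{Kle99}.

\begin{lem}\label{lem:trunc}
Let $(W,f)\in\Nmap_\tau$. Let $P'\to Z\to W$ be a factorization such that $Z\to W$ is $2$-connected and $Z\cup_{P'}M\to W$ is $2n$-connected. Then there is a factorization $P'\to W'\to Z$ with $W'$ finite and $W'\cup_{P'}M\simeq W$.
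\end{lem}

\begin{proof}
We treat one component of $W$ at a time, and use homology with coefficients in $\bZ[\pi_1W]$. Attach finitely many cells of dimension at most $2$ to $P'$, to obtain $Y\to Z$ inducing an equivalence of fundamental groupoids. Suppose that $Y\to Z$ is $(j-1)$-connected, where $2\leq j\leq2n$. Then
\[
\pi_j(Z,Y)\cong H_j(Z,Y)\longrightarrow H_j(W,Y\cup M)
\]
is bijective for $j<2n$ and surjective for $j=2n$. Its target is finitely generated, being the lowest homology of a finite free complex. By induction we obtain a finite $Y$, of dimension at most $2n-1$ relative to $P'$, such that $Y\to Z$ is $(2n-1)$-connected.

The pair $(W,M)$ has no cohomology above degree $2n$ with any local coefficients, so neither does $(W,Y\cup M)$. Hence the homology of the latter pair is concentrated in degree $2n$ and is stably free \cite{Wal65}. We make it free by wedging copies of $S^{2n-1}$ onto $Y$. Finally we lift a basis to $\pi_{2n}(Z,Y)$ and attach the corresponding cells.
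\end{proof}

\begin{lem}\label{lem:unstable}
For every $\sigma$, the map $\cN(P'_\bullet)\to\Nst_\bullet$ is $0$-cartesian.
\end{lem}

\begin{proof}
Fix a point of $\Nst_\sigma$. The proof has three steps.

\emph{Step 1: the fibers.} Let $G_\tau$ be the fiber of the composite
\[
\Sigma_WW\longrightarrow\Sigma_W(W,P')\xrightarrow{\ \phi\ }E
\]
over $W=W_\tau$. Let $Z_\tau\to W_\tau$ be the map whose fiber $Z_\tau(w)$ is the fiber of $\Omega^\infty G_\tau(w)\to\Omega^\infty\bS$ over $1$. A map $X\to Z_\tau$ over $W$ is then a nullhomotopy of $\Sigma_WX\to E$. Put
\[
R_\tau=P'_\sigma\cup\bigcup_{i\in\sigma\setminus\tau}C_i=P'_\tau\cup\bigcup_{i\in\sigma\setminus\tau}C_i,
\]
where $C_i$ is attached along $U_i'$ in the first expression and along $U_i$ in the second. Since $\phi$ is extended by zero, we have maps of cubes $R_\bullet\to Z_\bullet\to W_\bullet$.

Let $\cF_\tau$ be the fiber of $\cN(P'_\tau)\to\Nst_\tau$. We claim that it is the space of factorizations $P'_\tau\to W'\to Z_\tau$ such that $W'$ is finite and $W'\cup M_\tau\to W_\tau$ is an equivalence. Indeed, by (D3), a point of the fiber over $\Nmap_\tau$ is such a factorization of $P'\to W$, together with a nullhomotopy of the $E$-component of $z$. Identifying the projection to $E$ with $\phi$ amounts to a nullhomotopy of $\phi$ on $\Sigma_W(W',P')$, that is, to a lift of $W'$ to $Z_\tau$ relative to $P'$. The nullhomotopy of the $E$-component of $z$ is then prescribed. This proves the claim.

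Any map between two such factorizations is an equivalence. Indeed, both have the fundamental groupoid of $W$, and both have the homology of $(W,M)$ relative to $P'$.

Take a point of $\lim_{\tau\neq\sigma}\cF_\tau$. We must lift it to $\cF_\sigma$. It gives a punctured cube $W'_\tau\to Z_\tau$, indexed by $\tau\neq\sigma$. The fiber $F_\tau(w)$ of $W'_\tau\to W_\tau$ is $(n-1)$-connected, and $\Sigma^\infty_+F_\tau(w)\simeq G_\tau(w)$. Hence $Z_\tau(w)\simeq QF_\tau(w)$, naturally in $\tau$. By Lemma \ref{lem:E} and the Whitehead theorem, the faces of $F_\bullet(w)$ of dimension $r\geq 1$ are $(n+r-1)$-cocartesian. Applying Lemma \ref{lem:freud} over each $w\in W_\tau$, we see that
\begin{equation}\label{eq:rel}
W'_\tau\longrightarrow Z_\tau\times_{\lim_{\tau'\subsetneq\tau}Z_{\tau'}}\lim_{\tau'\subsetneq\tau}W'_{\tau'}
\end{equation}
is $(2n-1)$-connected for every $\tau\neq\sigma$.

\emph{Step 2: lifting the other handles.} Let $\cF^+_\tau$ be the space of factorizations $R_\tau\to W'\to Z_\tau$ whose restriction to $P'_\tau$ lies in $\cF_\tau$. These spaces form a cube under pushout along $R_\bullet$, and $\cF^+_\sigma=\cF_\sigma$. We lift our point to $\lim_{\tau\neq\sigma}\cF^+_\tau$.

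For $i\in\sigma$ and $\tau\subsetneq\sigma\setminus i$, the space $W'_\tau=W'_{\tau\cup i}\cup C_i$ already receives a map from $C_i$. So the only missing datum is, for each $i$, a lift of $C_i$ relative to $U_i$ along the map \eqref{eq:rel} for $\tau=\sigma\setminus i$. These lifts exist because $(C_i,U_i)$ has dimension at most $n\leq2n-1$.

We now have a punctured cube $R_\bullet\to W'_\bullet\to Z_\bullet$, and hence a map
\[
P'_\sigma\longrightarrow Z:=Z_\sigma\times_{\lim_{\tau\neq\sigma}Z_\tau}\lim_{\tau\neq\sigma}W'_\tau .
\]
It suffices to factor this map through a finite $W'_\sigma$ with $W'_\sigma\cup M_\sigma\simeq W_\sigma$. Indeed, the induced maps $W'_\sigma\cup_{R_\sigma}R_\tau\to W'_\tau$ are then maps between points of $\cF_\tau$, so they are equivalences.

\emph{Step 3: the homology of $Z$.} Fix $w\in W_\sigma$ and omit it from the notation. Let $F_\sigma$ be the fiber of $Z\to W_\sigma$. It completes $F_\bullet$ to a $\sigma$-cube. The matching map at $\sigma$ is a base change of that of $Z_\bullet$, which is $n$-connected by Lemma \ref{lem:E}. The other matching maps are $n$-connected by Step 1 and (BM1). So $F_\sigma$ is $(n-1)$-connected, and Lemma \ref{lem:freud} applies to the whole cube.

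Let $\epsilon\colon\Sigma^\infty_+F_\sigma\to G_\sigma$ be adjoint to $F_\sigma\to Z_\sigma$. With limits taken over $\tau\neq\sigma$, it induces the second map in
\[
F_\sigma\longrightarrow QF_\sigma\times_{\lim QF_\tau}\lim F_\tau\longrightarrow Z_\sigma\times_{\lim QF_\tau}\lim F_\tau=F_\sigma .
\]
The composite is the identity and the first map is $(2n-1)$-connected, so the second map is $2n$-connected. Its fiber is $\Omega^\infty$ of the fiber of $\epsilon$, which is a connective spectrum. Hence $\epsilon$ is $2n$-connected.

This holds for all $w$. So over $W=W_\sigma$ the map $\Sigma_W(Z,P')\to\mathrm{fib}(\phi)\simeq\Sigma_W(W,M)$ is $2n$-connected. Since $Z\to W$ is $n$-connected, the Hurewicz theorem shows that $Z\cup_{P'}M\to W$ is $2n$-connected. Lemma \ref{lem:trunc} now provides $W'_\sigma$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:gp}]
Part (a) is the case $\sigma=\emptyset$ of Lemmas \ref{lem:stable} and \ref{lem:unstable}. In the situation of (b), all three maps in \eqref{eq:factor} are $0$-cartesian.
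\end{proof}

Applying part (a) to $C_0=D^{2n-1}$ shows that every nonempty object of $\Cob$ has a base chart. We also obtain surgery below the middle dimension.

\begin{cor}\label{cor:surgery}
Assume that $B$ has a finite $n$-skeleton. Let $W\in\cN(P)$ have dimension $2n$, and suppose that $W\to B$ is $(j-1)$-connected, where $1\leq j\leq n$. Then surgery on finitely many embedded copies of $S^{j-1}\times D^{2n-j+1}$ makes the map to $B$ $j$-connected.
\end{cor}

\begin{proof}
Attach finitely many $j$-cells to $W$ to get a $j$-connected map $V\to B$. Deforming the cells to $b_0$ turns the attaching maps into a map $\coprod S^{j-1}\times D^{2n-j+1}\to W$ over $B$. Embed it by Proposition \ref{prop:gp}(a) and replace it by $\coprod D^j\times S^{2n-j}$, using the framing of $\partial(D^j\times D^{2n-j+1})$. The result maps to the trace $V$ by a $(2n-j)$-connected map over $B$, and $2n-j\geq j$.
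\end{proof}

\section{Surgery on morphisms: Proof of Theorem \ref{thmB}}\label{s4}

Let $\cC^k\subset\Cob$ be the subcategory of morphisms which are $k$-connected relative to their \emph{outgoing} boundary. Then $\cC^{-1}=\Cob$, and reversing cospans identifies $\cC^{n-1}$ with $\cH^{\mathrm{op}}$. So Theorem \ref{thmB} follows from the next statement.

\begin{prop}\label{prop:kappa}
For $0\leq\kappa\leq n-1$, the map $\B\cC^\kappa\to\B\cC^{\kappa-1}$ is an equivalence.
\end{prop}

We use the surgery move of \cite[Section 3]{GRW14}, written as a zigzag of natural transformations in the spirit of \cite{HS}. Proposition \ref{prop:gp} takes the place of transversality. Put $c=2n-\kappa\geq n+1$.

\subsection{The standard family}

For a poset $I$, an \emph{$I$-family} is a functor $I\to\Cob$. We also need $I$-families with a \emph{side boundary} $Y\colon I\to\Cob^\xi_{2n-1}$. Such a family consists of nullbordisms $P_i^\circ$ of the $Y(i)$, and compatible nullbordisms of the closed complexes $-P_i^\circ\cup Y(i\leq i')\cup P^\circ_{i'}$. Formally, $Y$ is a diagram in $\cX_{2n-2}$ indexed by the intervals of $I$. The family is a cospan $\emptyset\to W^\circ\leftarrow Y$ of such diagrams, in which intervals compose by pushout and every term satisfies duality. Gluing two families along common components of their side boundaries is a pushout of diagrams. It is therefore associative and natural in $I$.

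Write $S^\kappa=D^\kappa_-\cup D^\kappa_+$. Let $Y\colon[1]\to\Cob^\xi_{2n-1}$ be the morphism $D^\kappa_-\times S^{c-1}\colon\emptyset\to S^{\kappa-1}\times S^{c-1}$. Let $J$ be the poset $0\to1\leftarrow2$. The \emph{standard family} is the following $([1]\times J)$-family with side boundary $Y$:
\[
\begin{array}{c|ccc}
x\in J&\text{incoming end}&\text{cobordism}&\text{outgoing end}\\ \hline
0&\emptyset&D^\kappa_-\times D^c&S^{\kappa-1}\times D^c\\
1&S^\kappa\times S^{c-1}&S^\kappa\times S^{c-1}\times[0,1]&D^\kappa_+\times S^{c-1}\\
2&\emptyset&D^{\kappa+1}\times S^{c-1}&D^\kappa_+\times S^{c-1}
\end{array}
\]
The arrow $0\to1$ is given by $S^\kappa\times D^c$ at the incoming end and by $D^\kappa_+\times D^c$ at the outgoing end. Both composites in this square are $S^\kappa\times D^c$. The arrow $2\to1$ is given by $D^{\kappa+1}\times S^{c-1}$ at the incoming end and by the identity at the outgoing end. All framings come from $\partial(D^{\kappa+1}\times D^c)$, whose two halves we regard as nullbordisms of $S^\kappa\times S^{c-1}$. Relative to their outgoing boundaries, the components of $0\to1$ are $n$-connected and those of $2\to1$ are $\kappa$-connected.

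Given $\lambda\colon[p]\to[1]$, we can pull the standard family back to $[p]\times J$. We call the result a \emph{tube of type $\lambda$}. Gluing it to a $[p]$-family with side boundary $\lambda^*Y$ gives a functor $[p]\times J\to\Cob$. Its values at $0,1,2\in J$ are three $p$-simplices of the nerve of $\Cob$.

\begin{lem}\label{lem:conn}
Let $k\leq\kappa$. If the simplex at $0$ lies in $\cC^k$, then so do the simplices at $1$ and $2$.
\end{lem}

\begin{proof}
Fix $i\leq i'$ in $[p]$, and let $W_0,W_1,W_2$ be the three corresponding morphisms. We have $W_1\alpha=\alpha'W_0$ and $W_1\beta=\beta'W_2$, with $\alpha,\alpha'$ in $\cC^n$ and $\beta,\beta'$ in $\cC^\kappa$. Thus $W_1\alpha$ lies in $\cC^k$. The inclusion of $W_1$ in $W_1\alpha$ is $n$-connected and $n\geq k+1$, so $W_1$ lies in $\cC^k$. If $\lambda(i')=0$, then $W_2=W_0$. Otherwise $\beta'$ is the identity and $W_2=W_1\beta$.
\end{proof}

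\subsection{The space of surgery data}

Let $\tau\subset\{1,2,\ldots\}$ be finite. We call its elements \emph{colors}. Choose a finite list of maps $\lambda\colon[p]\to[1]$ for each color, and a $[p]$-family whose side boundary is the disjoint union of all the $\lambda^*Y$. Glue in the tubes, using one coordinate $x_l\in J$ for all tubes of color $l$. This gives a functor $[p]\times J^\tau\to\Cob$. Let $D_{p,\tau}$ be the space of all such choices which satisfy:
\begin{enumerate}
\item[(i)] the simplex at $0\in J^\tau$ lies in $\cC^{\kappa-1}$;
\item[(ii)] for each $l\in\tau$, the simplex with $x_l=2$ and all other coordinates $0$ lies in $\cC^\kappa$.
\end{enumerate}
This space is simplicial in $p$. It is contravariant in $\tau$, where a color is forgotten by gluing in its tubes at $0\in J$. Moreover $D_{p,\emptyset}=N_p\cC^{\kappa-1}$.

\begin{lem}\label{lem:data}
The map $\colim_{\tau\neq\emptyset}D_{p,\tau}\to N_p\cC^{\kappa-1}$ is an equivalence.
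\end{lem}

\begin{proof}
We check the assumption of Lemma \ref{lem:descent}.

Let $|\tau|=1$ and take a simplex of $\cC^{\kappa-1}$, with morphisms $W_i\colon P_{i-1}\to P_i$. For each $i$, choose finitely many maps $(D^\kappa,S^{\kappa-1})\to(W_i,P_i)$ such that the union of $P_i$ with these cells maps $\kappa$-connectedly to $W_i$. Since every $(W_j,P_j)$ is $(\kappa-1)$-connected, we can continue each cell by maps $S^{\kappa-1}\times[0,1]\to W_j$ running from $P_{j-1}$ to $P_j$, for all $j>i$. This gives a map to the simplex from a union of tubes, taken at $0\in J$. Each tube is contractible, so we can make it a map over $B$. We embed the tubes by Proposition \ref{prop:gp}(a), first in each $P_j$ and then in each $W_j$.

To check (ii), first set only the tubes starting in $W_i$ to $2$. This turns $W_i$ into a morphism $W_i'\colon P_{i-1}\to P_i'$ with
\begin{equation}\label{eq:drill}
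W_i=H\,W_i',
\end{equation}
where $H\colon P_i'\to P_i$ consists of handles of index $c$. The maps $P_i'\to H$ and $W_i'\to W_i$ are $n$-connected, and $H\to W_i$ is $\kappa$-connected by our choice of cells. So $W_i'$ lies in $\cC^\kappa$. By Lemma \ref{lem:conn}, this remains true after setting the other tubes to $2$.

Now let $|\tau|\geq2$. A point in the target of the matching map fixes all the lists of types. Conditions (i) and (ii) each involve at most one color, so any lift satisfies them. The space of $[p]$-families with a given side boundary $Y'$ maps to $\prod_j\cN(Y'(j))$, and its fiber over $(P_j^\circ)$ is
\[
\prod_j\cN\big(-P^\circ_{j-1}\cup Y'(j-1\leq j)\cup P_j^\circ\big).
\]
Forgetting a color acts on both products by moves of index $\geq c\geq n+1$. By Proposition \ref{prop:gp}(b), with any one color in the role of $0$, the cube of bases is $0$-cartesian (take $m=2n-1$), and so are the cubes of fibers (take $m=2n$). Hence the matching map is surjective on $\pi_0$.
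\end{proof}

Applying \eqref{eq:drill} with $p=1$ for $\kappa=0,\ldots,n-1$ in turn gives the following.

\begin{cor}\label{cor:factor}
Every morphism of $\Cob$ factors as $H M_0$, where $M_0$ lies in $\cC^{n-1}$ and $H$ is a composite of elementary moves of index at least $n+1$.
\end{cor}

\begin{proof}[Proof of Proposition \ref{prop:kappa}]
Let $D$ be the colimit of $D_{p,\tau}$ over all $[p]$ and all $\tau\neq\emptyset$. Define $D'$ in the same way from the preimages $D'_{p,\tau}$ of $N_p\cC^\kappa$. By Lemma \ref{lem:data}, we have $D\simeq\B\cC^{\kappa-1}$ and $D'\simeq\B\cC^\kappa$.

By Lemma \ref{lem:conn}, gluing gives maps $D_{p,\tau}\to\Map([p]\times J^\tau,\cC^{\kappa-1})$. They are natural in $p$ and $\tau$, where $J^{\tau'}\to J^\tau$ is extension by $0$. Let $J_2^\tau\subset J^\tau$ consist of the points with some coordinate equal to $2$. It is the union of the downward closed subsets $\{x_l=2\}$, all of whose intersections are contractible. So it is contractible, as are $\{0\}$ and $J^\tau$.

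For each of these three posets $I$, the space $\Map(\B([p]\times I),\B\cC^{\kappa-1})$ is naturally equivalent to $\B\cC^{\kappa-1}$. Restriction to $[p]\times I$ therefore defines a map $D\to\B\cC^{\kappa-1}$. The inclusions $\{0\}\subset J^\tau\supset J_2^\tau$ show that the three maps are homotopic. The map for $\{0\}$ is the equivalence above. By (ii) and Lemma \ref{lem:conn}, the map for $J_2^\tau$ factors through a map $\rho\colon D\to\B\cC^\kappa$. So $\rho$ is a right inverse of the inclusion.

On $D'_{p,\tau}$, the functors on $[p]\times J^\tau$ take all their values in $\cC^\kappa$. The same homotopies therefore identify $\rho|_{D'}$ with the equivalence $D'\simeq\B\cC^\kappa$. So $\rho$ is also a left inverse.
\end{proof}

\section{Gluing and stable homology: Proof of Theorem \ref{thmC}}\label{s5}

We first prove a statement about path components. We then treat handles of index $n$, handles of higher index, and finally arbitrary morphisms of $\cH$. The last step needs its own argument, since we do not have handle decompositions. As in \cite{GRW17}, we study a morphism $M$ through its double $\overline MM$.

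\subsection{A stable classification}

The following is a Poincar\'e analogue of a case of Kreck's stable classification theorem \cite{Kre}. Its proof uses a fiberwise stable Hopf invariant, a familiar tool in Poincar\'e surgery.

\begin{prop}\label{prop:kreck}
Let $P$ have a base chart and let $W\in\cN_n(P)$. Let $M\colon P\to P'$ be $(n-1)$-connected relative to each end. Then $s^a\overline MMW\simeq s^bW$ for some $a,b\geq0$.
\end{prop}

\begin{proof}
Consider cospans $\emptyset\to X\leftarrow P$ in $\cX_{2n-1}$, with no duality or finiteness condition. We call maps of such cospans \emph{normal maps}. A normal map to a Poincar\'e pair has degree one, so it is surjective on homology with any local coefficients. Put $\pi=\pi_1W$ and $\Lambda=\bZ[\pi]$.

\emph{Step 1: a quadratic invariant.} Let $X\to W$ be an $n$-connected map of spaces. Let $F$ be its fiber over the base chart, and put $K(X)=\pi_nF=H_{n+1}(W,X;\Lambda)$. Let $Q_WX\to W$ be obtained by applying $Q$ to the fibers. Making $X\to W$ into a normal map means lifting $P$ to $X$ and lifting $[W]$ to $T(X,P)$. By (D1), this is the same as giving a map of pairs
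\[
q\colon(W,P)\longrightarrow(Q_WX,X)\quad\text{over }W.
\]
By the Snaith splitting \cite{Sna} and the Hurewicz theorem, the pair $(QF,F)$ is $(2n-1)$-connected, and
\[
\pi_{2n}(QF,F)\cong(K(X)\otimes K(X))_{C_2}
\]
naturally, where $C_2$ acts by $(-1)^n$ times the flip. Hence there is a single obstruction $\omega(X)$ to compressing $q$ into $X$, that is, to a normal section $W\to X$. It lies in $H^{2n}(W,P;\pi_{2n}(QF,F))$. By duality this is the group of $\pi$-coinvariants of $(K(X)\otimes K(X))_{C_2}$, twisted by the orientation character. The obstruction is natural for normal maps over $W$.

Pinching at the base chart gives a map $(W,P)\to(W\vee D^{2n},P\vee S^{2n-1})$. Using it we can add an element $\gamma\in\pi_{2n}(QF,F)$ to $q$, and this adds the class of $\gamma$ to $\omega$.

\emph{Step 2: the invariant of a double.} Put $V=W\cup_PM$, regarded as a cospan ending at $P$, and put $W_1=\overline MMW$. By duality, $(V,W)$ has no cohomology above degree $n$. Since $W\to B$ is $n$-connected, the normal map $W\to V$ has a retraction over $B$. Together with the fold map, this gives $n$-connected normal maps $W_1\to V\to W$.

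There is an exact sequence $0\to L\to K(W_1)\to K(V)\to0$, with $L=H_n(M,P';\Lambda)$ and $K(V)=H_n(M,P;\Lambda)$. By duality, these two modules are the only homology groups of the respective pairs, and they are stably free of the same rank $l$. We have $\omega(V)=0$, because $V\to W$ has a normal section. So $\omega(W_1)$ lies in the image of $K(W_1)\otimes L$.

Apply this first to $B=\ast$, $W=D^{2n}$ and $M=t$. Then $W_1=W_{1,1}$ and $L$ is generated by one element $f$, so $\omega(W_{1,1})=e\otimes f$ for some $e$. The map $e\vee f\colon S^n\vee S^n\to W_{1,1}$ therefore underlies a normal map. Hence $e,f$ generate $H_n(W_{1,1})$, and so they form a basis.

It follows that in general $sX$ is $X\vee S^n\vee S^n$, with $q$ replaced by $q+e\otimes f$. Now suppose that $\omega(X)$ is the class of $\gamma=\sum_{i=1}^bx_i\otimes y_i$. Then $q-\gamma$ compresses to a section $W\to X$. Together with the maps $x_i$ and $y_i$, this section defines a normal map $s^bW\to X$ over $W$.

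\emph{Step 3: conclusion.} Take $X=s^aW_1$. Then $K(X)=K(W_1)\oplus\Lambda^{2a}$ and $\omega(X)=\omega(W_1)+\sum_i e_i\otimes f_i$. For large $a$, the module $L\oplus\langle f_1,\ldots,f_a\rangle$ has a basis $y_1,\ldots,y_b$, with $b=l+a$. By Step 2, we can write $\omega(X)=\sum_i x_i\otimes y_i$, and we get a normal map $s^bW\to X$ over $W$.

This map induces a surjection from $K(s^bW)=\Lambda^{2b}$ onto $K(X)$, which is stably free of rank $2b$. The kernel is stably free of rank $0$. It vanishes by Kaplansky's theorem that one-sided inverses of square matrices over $\bZ[\pi]$ are two-sided \cite{Kap}. So $s^bW\to X$ is an isomorphism on $\pi_1$ and on homology with coefficients in $\Lambda$. It is therefore an equivalence.
\end{proof}

\subsection{Handles of the middle dimension}\label{s52}

To obtain acyclicity in Theorem \ref{thmA}, we work with twisted coefficients. Put $\Pi=\pi_2\B\Cob$. The first $k$-invariant of a connected infinite loop space factors through $\mathrm{Sq}^2$ applied to a class of degree $1$, so it vanishes. We can therefore choose a map $\B\Cob\to K(\Pi,2)$ which is an isomorphism on $\pi_2$ at every basepoint. The mapping spaces of the fiber of $\Cob\to K(\Pi,2)$ are principal $\Pi$-covers of those of $\Cob$. They are pulled back from the componentwise universal covers of the path spaces of $\B\Cob$.

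For a space over one of these path spaces, let $\Hc_*$ denote the integral homology of the induced cover. Composition with a morphism induces a $\bZ[\Pi]$-linear map on $\Hc_*$, well defined up to an element of $\Pi$. For an object $P$ with a base chart, put
\[
\bH(P)=\Hc_*(\cN_n(P))[s^{-1}].
\]
A morphism of $\cH$ which is a product on the base chart commutes with $s$. On $\Hc_*$ it does so up to an element of $\Pi$, so it induces a map on $\bH$. We prove Theorem \ref{thmC} for $\bH$. This implies the untwisted statement by taking homotopy orbits for $\Pi$.

In the rest of this section we use the framed manifolds
\[
A=S^{n-1}\times D^{n+1},\qquad A'=D^n\times S^n,\qquad S=S^{n-1}\times S^n
\]
inside $\partial(D^n\times D^{n+1})$. We regard $A$ and $A'$ as moves $S\to\emptyset$. They have index $\geq n+1$ and index $\geq n$ respectively.

\begin{prop}\label{prop:middle}
An elementary move $h\colon P\to P'$ of index $n$, in a chart disjoint from the base chart, induces an isomorphism on $\bH$.
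\end{prop}

\begin{proof}
Since $\overline h$ is also elementary of index $n$, it suffices to show that $u=\overline hh$ acts invertibly on $\bH(P)$. Let $U=S^{n-1}\times D^n$ be the chart along which $h$ is attached.

\emph{Step 1: remembering the surgeries.} The double $u$ is obtained from the cylinder by surgery on a framed embedding of $A$ in $U\times[0,1]$. Let $\hat u\colon P\to P\sqcup S$ be the complement of this embedding. Then $A\hat u=\id$ and $A'\hat u=u$. Define $\hat s$ in the same way from $s=\overline t\,t$.

Let $\cE_j(P)=\cN(P\sqcup S^{\sqcup j})$ for $j\geq0$. Filling in all copies of $S$ by $A$, or by $A'$, gives two maps $\alpha,\alpha'\colon\cE_j(P)\to\cN(P)$. The maps $\hat u,\hat s\colon\cE_j(P)\to\cE_{j+1}(P)$ commute with $\alpha$, while $\alpha'$ takes them to $u$ and $s$. Let $\cE_j(W)$ be the fiber of $\alpha$ over $W$. It is the space of $j$ disjointly embedded copies of $A$ in $W$.

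\emph{Step 2: drilling.} We may shrink the supports of $\hat u$ and $\hat s$ inside their charts. Away from these supports, choose parallel copies $h_1,h_2,\ldots$ of $h$. Choose also parallel copies $k_1,k_2,\ldots$ of a framed $1$-handle with one foot in $U$ and one in the base chart, disjoint from everything else. Let $P_\tau$ be obtained from $P$ by the moves $h_i$ and $k_i$ with $i\in\tau$. The reversed moves $C_i=\overline{h_i}\sqcup\overline{k_i}\colon P_{\tau\cup i}\to P_\tau$ have index $\geq n$, and they commute with $\hat u$ and $\hat s$.

If $\tau\neq\emptyset$, then $U$ and the base chart become one connected chart $U_\tau$ of $P_\tau$. Both embeddings of $A$ are nullhomotopic in $U_\tau\times[0,1]$. They are therefore isotopic as framed embeddings. Indeed, by the Smale--Hirsch theorem they are regularly homotopic compatibly with the stable framings, because $O/O(2n)$ is $(2n-1)$-connected. Moreover, a generic regular homotopy of $S^{n-1}$ in a $2n$-manifold is an isotopy. So $\hat u$ and $\hat s$ are homotopic as morphisms $P_\tau\to P_\tau\sqcup S$, compatibly with their identifications as right inverses of $A$.

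Let $\cN^*\subset\cN(P)$ be the union of the components hit by $\cN(P_{\{1\}})$. It is preserved by $s$. We claim that each $W\in\cN_n(P)$ has a stabilization in $\cN^*$. By Proposition \ref{prop:kreck}, we have $s^bW\simeq\overline{h_1}W_1$ with $W_1=s^ah_1W$. The map $W_1\to B$ is $n$-connected, so the handle $k_1$ maps to $W_1$ over $B$ and relative to its feet. Embedding it by Proposition \ref{prop:gp}(a) proves the claim.

\emph{Step 3: nilpotence.} Consider sequences of $\bZ[\Pi]$-modules $G_j$ with linear maps $\hat u,\hat s\colon G_j\to G_{j+1}$. Call such a sequence \emph{nilpotent} if every element is killed by some composite of maps of the form $\hat u-\gamma\hat s$, with $\gamma\in\Pi$. This property passes to subobjects, quotients, extensions and direct sums. So it passes from the first page of a first quadrant spectral sequence to its abutment.

Let $W\in\cN^*$. By Lemma \ref{lem:parallel}, it has compatible lifts $W_\tau\in\cN(P_\tau)$ for all finite $\tau$. Apply Proposition \ref{prop:gp}(b) with $C_0=A^{\sqcup j}$, and then Lemma \ref{lem:descent}. We obtain equivalences
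\[
\colim_{\tau\neq\emptyset}\cE_j(W_\tau)\simeq\cE_j(W)
\]
compatible with $\hat u$ and $\hat s$. By Step 2, on each $\Hc_*(\cE_j(W_\tau))$ with $\tau\neq\emptyset$ we have $\hat u=\gamma\hat s$ for some $\gamma\in\Pi$. The spectral sequence of the colimit shows that the sequence $\Hc_*(\cE_j(W))$ is nilpotent. The Serre spectral sequence of $\alpha$ then shows the same for the homology of the subspaces $\alpha^{-1}(\cN^*)\subset\cE_j(P)$.

\emph{Step 4: conclusion.} For $j=0$, both $\alpha$ and $\alpha'$ are the identity of $\cN(P)$. Applying $\alpha'$ to the result of Step 3, we see that every class in $\Hc_*(\cN^*)$ is killed by a product of factors $u-\gamma s$. By the claim in Step 2, the same holds for every $x\in\bH(P)$. Expand the product, using that $u$ and $s$ commute up to an element of $\Pi$. This gives
\[
s^Nx=u\,p\,x=p'\,u\,x
\]
for some $N$ and some polynomials $p,p'$ in $u$ and $s$ over $\bZ[\Pi]$. Since $s$ is invertible on $\bH(P)$, the first equation shows that $u$ is surjective, and the second that it is injective.
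\end{proof}

\subsection{The general case}

The induction in the next proof follows \cite{GRW17}.

\begin{prop}\label{prop:high}
An elementary move of index $c\geq n$, in a chart disjoint from the base chart, induces an isomorphism on $\bH$.
\end{prop}

\begin{proof}
The case $c=n$ is Proposition \ref{prop:middle}. Let $c>n$, let $P$ be the target of the move, and form the diagram $P_\tau$ of its parallel copies. For $W_\tau\in\cN(P_\tau)$ with image $W\in\cN(P)$, the map $W_\tau\to W$ is $n$-connected. So $\cN_n(P_\tau)$ is the full preimage of $\cN_n(P)$.

The matching maps of $\tau\mapsto\cN_n(P_\tau)$ at nonempty $\tau$ are surjective on $\pi_0$. For $|\tau|\geq2$ this is Proposition \ref{prop:gp}(b). For $|\tau|=1$ it is Proposition \ref{prop:gp}(a): the required map $f$ exists because $W\to B$ is $n$-connected and $2n-c<n$. By Lemma \ref{lem:descent}, we get $\colim_{\tau\neq\emptyset}\cN_n(P_\tau)\simeq\cN_n(P)$, compatibly with $s$.

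By Lemma \ref{lem:parallel} and induction on $c$, all maps between the $\bH(P_\tau)$ with $\tau\neq\emptyset$ are isomorphisms. The poset of nonempty finite sets $\tau$ is contractible, so $\bH(P_{\{1\}})\to\bH(P)$ is an isomorphism.
\end{proof}

\begin{cor}\label{cor:interior}
Let $e\colon P\to P$ be obtained from the cylinder by surgery on copies of $A$ embedded in $P^\circ\times[0,1]$, where $P^\circ$ is the complement of the base chart. Then $e$ lies in $\cH$ and induces an isomorphism on $\bH$.
\end{cor}

\begin{proof}
The complement of the embedded copies is a morphism $X\colon P\to P\sqcup S^{\sqcup j}$ which is a product on the base chart. It lies in $\cH$, because its inclusion in the cylinder is $n$-connected. We have $A^{\sqcup j}X=\id$ and $A'^{\sqcup j}X=e$. Both $A$ and $A'$ are composites of elementary moves of index at least $n$, so the claim follows from Proposition \ref{prop:high}.
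\end{proof}

\begin{proof}[Proof of Theorem \ref{thmC}]
Fix a base chart in $K$. Call a morphism $P\to P'$ of $\cH$ \emph{good} if $\bH(K\sqcup P)\to\bH(K\sqcup P')$ is an isomorphism. Factor a given morphism of $\cH$ as $HM$ using Corollary \ref{cor:factor}. Then $H$ is good by Proposition \ref{prop:high}. The inclusion of $M$ in $HM$ is $n$-connected, so $M$ is $(n-1)$-connected relative to each end. Treating one component at a time, we may assume that $M$ is connected. By symmetry, it suffices to show that $\overline MM$ is good.

For this we use $M$ itself in place of $B$, with a basepoint joined to $b_0$ by a path in $B$. The map $P\to M$ is $(n-1)$-connected. By Corollary \ref{cor:surgery}, surgery on copies of $A$ turns the cylinder on $P$ into a morphism $e\colon P\to P$ for which $e\to M$ is $n$-connected. Choose a base chart in $P$, with stabilization $s_P$. Apply Proposition \ref{prop:kreck} over $M$ to $e\in\cN_n(-P\sqcup P)$ and the morphism $\id\sqcup M$. It gives an equivalence
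\[
s_P^a\,\overline MM\,e\simeq s_P^b\,e
\]
over $M$, and hence over $B$. The morphism $s_P$ is good by Proposition \ref{prop:middle}, and $e$ is good by Corollary \ref{cor:interior}. So $\overline MM$ is good.
\end{proof}

\section{Group completion: Proof of Theorem \ref{thmA}}\label{s6}

We use the group completion theorem of \cite{MS} in the following form; see \cite[Section 7]{GMTW}. Suppose that a functor $F$ from a category $\cC$ to spaces sends all morphisms to homology equivalences. Then for every object $x$, the map from $F(x)$ to the fiber of $\colim F\to\B\cC$ over $x$ is a homology equivalence.

\begin{proof}[Proof of Theorem \ref{thmA}]
We first construct an auxiliary object. Applying Corollary \ref{cor:surgery} repeatedly to $S^{2n}$ gives a point of $\cN_n(\emptyset)$. Factor it as $HM_0$ using Corollary \ref{cor:factor}, with $M_0\colon\emptyset\to K$. Then $K\to B$ is $(n-1)$-connected, and $\overline{M_0}\colon K\to\emptyset$ lies in $\cH$.

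Choose a base chart in $K$, with complement $K^\circ$ and stabilization $s_K$. Apply Corollary \ref{cor:surgery} with $j=n$ to $K^\circ\times[0,1]$. We get a morphism $e\colon K\to K$ as in Corollary \ref{cor:interior} for which $e\to B$ is $n$-connected. It is $(n-1)$-connected relative to each end.

Let $P$ be any object, possibly empty. We have inclusions of unions of components
\[
\cN_n(K\sqcup P)\subset\cH(-K,P)\subset\cN(K\sqcup P).
\]
Gluing $es_K$ along $K$ is precomposition with an endomorphism of $-K$ in $\cH$. It carries $\cH(-K,P)$ into $\cN_n(K\sqcup P)$.

Let $\widetilde\cH$ be the fiber of the composite of $K\sqcup-\colon\cH\to\Cob$ with the map to $K(\Pi,2)$. Let $F$ be the mapping telescope of a lift of $es_K$ acting on the corepresented functor $\widetilde\cH(-K,-)$. Then $\colim F$ is contractible. Since $e$ commutes with $s_K$ and acts invertibly on $\bH$, we have
\[
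H_*(F(P))\cong\Hc_*(\cN_n(K\sqcup P))[(es_K)^{-1}]\cong\Hc_*(\cN_n(K\sqcup P))[s_K^{-1}].
\]
So $F$ sends all morphisms to homology equivalences, by the twisted form of Theorem \ref{thmC} proved in Section \ref{s5}. By the group completion theorem, $F(P)\to\Omega_{-K,P}\B\widetilde\cH$ is a homology equivalence. By Theorem \ref{thmB}, the target is the $\Pi$-cover of $\Omega_{-K,P}\B\Cob\simeq\Omega_{\emptyset,K\sqcup P}\B\Cob$. Hence the canonical map
\begin{equation}\label{eq:final}
\Hc_*(\cN_n(K\sqcup P))[s_K^{-1}]\longrightarrow\Hc_*(\Omega_{\emptyset,K\sqcup P}\B\Cob)
\end{equation}
is an isomorphism.

Now let $P$ be nonempty, with stabilization $s$. By Proposition \ref{prop:middle}, each of $s$ and $s_K$ becomes invertible on $\Hc_*(\cN_n(K\sqcup P))$ once the other is inverted. So \eqref{eq:final} remains an isomorphism with $s$ in place of $s_K$. Next we compose with $\overline{M_0}\colon K\to\emptyset$. This is an equivalence on path spaces. It is an isomorphism on the left-hand side by Theorem \ref{thmC}, with the roles of $K$ and $P$ exchanged. We conclude that
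\[
\Hc_*(\cN_n(P))[s^{-1}]\longrightarrow\Hc_*(\Omega_{\emptyset,P}\B\Cob)
\]
is an isomorphism. Thus the map of Theorem \ref{thmA} becomes a homology equivalence after pulling back to the universal cover of each component of its target. It is therefore acyclic.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:haut}]
The space $B$ has a finite $n$-skeleton, since $W\to B$ is $n$-connected. The pair $(s^gW,P)$ is $(n-1)$-connected, and the fibers of $\xi$ have no homotopy in degrees $\geq n$. So the space of $\xi$-structures on $s^gW$ relative to $P$, being nonempty, is contractible. The component of $s^gW$ in $\cN_n(P)$ is therefore $\B\haut_\partial(W\natural W_{g,1})$. Now restrict Theorem \ref{thmA} to the component of $W$. An acyclic map to a space with abelian fundamental group is the plus construction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:picot}]
Take $B=X\times\mathrm{BSG}$. It has a finite $n$-skeleton, because $\mathrm{BSG}$ is simply connected with finite homotopy groups. Corollary \ref{cor:surgery}, applied repeatedly to $D^{2n}$, produces $W$. The main statement is Theorem \ref{thmA} restricted to the component of $W$. For the example, $\pi_2\mathrm{BSG}=\bZ/2$ is detected by $w_2$, so the Spivak fibration of $\mathbb{CP}^2\setminus\mathrm{int}(D^4)$ is a $2$-connected map to $\mathrm{BSG}$.
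\end{proof}

\begin{rk}\label{rk:sharp}
Theorem \ref{thmA} is false for $n=1$, $B=\mathrm{BSG}$ and $P=S^1$. Diffeomorphisms and self-equivalences of a surface with boundary have equivalent classifying spaces. So the Madsen--Weiss theorem identifies the homology of the source with that of $\Omega^\infty\mathrm{MTSO}(2)$. By \cite[Theorem B]{Pic}, the map $\Omega^\infty\mathrm{MTSO}(2)\to\Omega\B\Cob_2^{\mathrm{SG}}$ has fiber $\Omega^{\infty+1}\Sigma^\infty C$, where $C$ is the cofiber of $\mathrm{BSO}(3)\to\B\haut^+(S^2)$. The space $C$ is $2$-connected and not contractible, so this map of infinite loop spaces is not a homology equivalence. In our proof, the assumption $n\geq2$ first enters in Section \ref{s3}, where removing a handle of index at least $n+1$ must not change the fundamental group.
\end{rk}

\end{document}
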